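\documentclass[12pt]{amsart}
\usepackage{amssymb, amsmath}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lemma}[Thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fL}{\mathfrak L}
\newcommand{\cX}{\mathcal X}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\hW}{\widehat W}
\newcommand{\hP}{\widehat\Phi}
\newcommand{\hQ}{\widehat Q}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Lie}{\mathrm{Lie}\,}
\newcommand{\hgt}{\mathrm{ht}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ii}{\mathrm i}
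\newcommand{\dd}{\mathsf d}
\newcommand{\one}{\mathbf 1}

\begin{document}
\title{Wall-crossings and S-duality for Wild Hitchin Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Given a simple group, we compute the equivariant quantum cohomology of its wild Hitchin spaces of Coxeter type in terms of elliptic Dunkl operators. We then prove that the Gromov-Witten classes of every genus converge, continue meromorphically, and are exchanged with those of the Langlands dual group by $\tau\mapsto -1/m\tau$, where $m$ is the lacing number. For these spaces, this is the S-duality predicted by Bershadsky, Johansen, Sadov, and Vafa and by Harvey, Moore, and Strominger. We also obtain a wall-crossing formula and a holomorphic anomaly equation in all genera.
\end{abstract}

\maketitle

\section{Introduction}

The Hitchin space of a reductive group $G$ is a holomorphic symplectic quotient whose points are $G$-Higgs bundles on a curve. For the symplectic quotients which come from double quivers, Kim and Lee \cite{KL} count curves by means of twisted quiver bundles. They determine how the counts change when a stability parameter crosses a wall.

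For a Hitchin space one expects a symmetry beyond wall-crossings. Its complexified K\"ahler parameters include a point $\tau$ of the upper half plane. According to \cite{BJSV, HMS, KW}, the S-duality of gauge theory identifies the sigma models into the Hitchin spaces of Langlands dual groups. It replaces $\tau$ by $-1/m\tau$, where $m$ is the lacing number. Curves are counted by power series in $e^{2\pi\ii\tau}$, so this prediction concerns all degrees at once.

In this paper we prove it, for every simple group and in every genus, for the wild Hitchin spaces $X$ of \cite{BBMY} of slope $d/h$. Here $h$ is the Coxeter number and $d$ is prime to $h$. These spaces parameterize Higgs bundles on $\PP^1$ with one tame and one irregular pole.

First, we determine the equivariant quantum cohomology ring of $X$ (see Theorem~\ref{QH}). This is our first main result. It is an affine analogue of the theorem of Braverman, Maulik, and Okounkov on the Springer resolution \cite{BMO}, and we use their deformation method. The cohomology is the Cherednik module studied in \cite{VV, OY}, and divisors act on it through the elliptic Dunkl operators of \cite{BFV, Ch1}.

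Next, we pass to higher genus by the Givental-Teleman classification. The quantum connection determines the $R$-matrix only up to constants of integration, and these must be controlled far from the large volume limit. We show that the shift operator of the equivariant parameter has no monodromy, and that it determines the $R$-matrix algebraically. Hence all Gromov-Witten classes are meromorphic functions on the whole K\"ahler parameter space (see Corollary~\ref{mero}).

Finally, we prove the wall-crossing formula and S-duality for these classes (see Theorem~\ref{main}). This is our second main result. It implies a holomorphic anomaly equation, which we derive in section~\ref{anomaly}.

Nesterov \cite{Ne} studied S-duality for genus one invariants of $SL_n$ and $PGL_n$ Hitchin spaces. Jiang and Tseng \cite{JT} consider the quantum cohomology of Hitchin systems in connection with Fourier-Mukai transforms. Oberdieck and Pixton \cite{OP2} computed quantum multiplication by divisors on Hilbert schemes of elliptic surfaces. Analytic continuation within the Givental formalism was used for other targets in \cite{PT, CI}. Our proof needs isolated fixed points, so it does not cover Hitchin spaces of curves of positive genus. We also do not locate the poles of the higher genus classes.

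\section{Quantum Cohomology}

The goal of this section is a formula for quantum multiplication by divisors (see Theorem~\ref{QH}). We deform Higgs fields to connections, for which the rational curves are easy to list.

\subsection{Affine root systems}
Let $G$ be a simple, simply connected complex group of rank $r$ and Coxeter number $h$. Denote its Lie algebra, Cartan subalgebra, roots, and Weyl group by $\fg$, $\ft$, $\Phi$, $W$. Identify $\ft$ with $\ft^*$ by the invariant form for which long roots have square length $2$. Then $\alpha^\vee=\ell_\alpha\alpha$ with $\ell_\alpha\in\{1,m\}$, where $m\in\{1,2,3\}$ is the lacing number. Fix an orthonormal basis $v_1,\dots,v_r$ of $\ft$.

For the untwisted affine algebra we write
\[ \hat\ft=\ft\oplus\CC K\oplus\CC\dd,\qquad \hat\ft^*=\ft\oplus\CC\Lambda\oplus\CC\delta,\qquad \dd=t\,\partial/\partial t . \]
The real roots are $\hP=\Phi+\ZZ\delta$, and $(\alpha+k\delta)^\vee=\alpha^\vee+k\ell_\alpha K$. Let $\alpha_0,\dots,\alpha_r$ be the simple roots, $\hW$ the affine Weyl group, and $\hQ_+\subset\hQ$ the monoid and the lattice spanned by the $\alpha_i^\vee$. Fix $\varrho\in\hat\ft$ with $\alpha_i(\varrho)=1$ for all $i$, and put $\hgt(\alpha)=\alpha(\varrho)$. Thus $\hgt(\delta)=h$. Put $\fb=\hat\ft/\CC K=\ft\oplus\CC\dd$. Each $\beta\in\hQ$ defines a linear form $(\beta,\cdot)$ on $\fb$, which is proportional to $\alpha$ when $\beta=\alpha^\vee$.

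Grade $\fL=\fg[t,t^{-1}]=\bigoplus\fL_k$ by height. Fix an integer $d>1$ prime to $h$. Let $\psi\in\fL_d$ be a sum of nonzero root vectors, one for each root of height $d$. The principal automorphism of $\fg$ of order $h$ is conjugate to each of its powers prime to $h$, so $\psi|_{t=1}$ is conjugate to a cyclic element of Kostant \cite{Ko}. Hence $\psi$ is regular semisimple, and its centralizer $\fs=\bigoplus\fs_k$ has $\fs_0=0$. Since $\mathrm{ad}\,\psi$ and $t$ act invertibly on $\fL/\fs$, we have $\dim\fL_k/\fs_k=r$ for all $k$.

\subsection{Wild Hitchin spaces}
Subspaces such as $\fL_{>0}$ and $\fL_{\le0}$ will be completed when necessary. Let $I\subset G((t))$ be the Iwahori subgroup with Lie algebra $\fL_{\ge0}$, and let $\Fl=G((t))/I$. Let $K_\infty\subset G((t^{-1}))$ be the prounipotent group with Lie algebra $\mathfrak k=\fL_{\le-d}+\fs_{<0}$.

Let $\cX\to\fb$ be the stack whose fiber $\cX_\mu$ parameterizes:
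\begin{itemize}
\item a $G$-bundle on $\PP^1$ with level structures $I$ at $0$ and $K_\infty$ at $\infty$;
\item a $\delta(\mu)$-connection $\nabla$ on it over $\PP^1\setminus\{0,\infty\}$, such that $\nabla_\dd$ lies in $\mu+\fL_{>0}$ at $0$ and in $\delta(\mu)\dd+\psi+\fL_{\le0}$ at $\infty$.
\end{itemize}
An element $\zeta\in\Gm$ acts by $\zeta^d\,\mathrm{Ad}(\zeta^{-\varrho})$, hence with weight $d$ on $\fb$. The {\em wild Hitchin space} is $X=\cX_0$.

We use the following results of \cite[Section 2]{BBMY}, for the elliptic homogeneous element $\psi$. The stack $X$ is a smooth symplectic algebraic space of dimension
\[ 2n=r(d-1). \]
Its Hitchin map is a proper equivariant map to an affine space which $\Gm$ contracts to a point. The affine Springer fiber $\{gI : \mathrm{Ad}(g^{-1})\psi\in\fL_{>0}\}$, a projective subvariety of $\Fl$, maps homeomorphically onto the central fiber.

An integral weight $\lambda\in\hat\ft^*/\CC\delta$ defines a line bundle $\cL_\lambda$ on the stack of bundles with level $I$ at $0$. It restricts to the standard line bundle on the copy of $\Fl$ formed by the modifications at $0$ of any given bundle \cite{LS}. The {\em class} of a complete curve in $\cX$ is the element $\beta\in\hQ$ with $\deg\cL_\lambda=\langle\lambda,\beta\rangle$. For regular dominant $\lambda$, the bundle $\cL_\lambda$ is ample on the central fiber. By the contracting action, $X$ is therefore projective over the Hitchin base, and its curves have classes in $\hQ_+$.

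Let $P$ be either $I$ or the parahoric subgroup $P_i\supset I$ attached to $\alpha_i$. Denote its prounipotent radical by $P^+$, and put $L_P=P/P^+$ and $\mathfrak l_P=(\CC\dd+\Lie P)/\Lie P^+$. Define $\cX_P$ in the same way as $\cX=\cX_I$, with level $P$ and with $\nabla_\dd\in\CC\dd+\Lie P$ at $0$.

\begin{Lemma}\label{smooth}
The residue map $\cX_P\to[\mathfrak l_P/L_P]$ is smooth. The stack $\cX$ is a quasiprojective scheme, smooth over $\fb$.
\end{Lemma}

\begin{proof}
We claim that no nonzero $\nabla$-invariant $\CC((t^{-1}))$-subspace of $\fg((t^{-1}))$ consists of nilpotent elements. Indeed, the leading term $x$ of a nonzero element of such a subspace is nilpotent. So $[\psi,x]\ne0$, and it is again such a leading term. The same holds for $t^{\pm1}x$. As $d$ is prime to $h$, we reach a nonzero nilpotent element of $\fL_0=\ft$, which is absurd.

The relative deformation complex of the residue map is $\nabla_\dd:\mathcal A^0\to\mathcal A^1$. Both sheaves consist of sections of the adjoint bundle lying in $\Lie P^+$ at $0$. At $\infty$ they lie in $\mathfrak k$ and $\fL_{\le0}$, respectively. By Serre duality, the obstruction space is dual to the space of flat sections lying in $\Lie P$ at $0$ and in $\fL_{<0}$ at $\infty$. The invariant polynomials of such a section are regular on $\PP^1$ and vanish at $\infty$. So the section is nilpotent, and it is zero by the claim. This proves smoothness. Automorphism groups are unipotent and their Lie algebras consist of such sections, so they are trivial.

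The claim also shows that $\nabla$ preserves no proper parabolic reduction, so the underlying meromorphic $\delta(\mu)$-connection is stable. By \cite[Theorem 1]{HZ}, the semistable objects with bounded poles have a good moduli space which is quasiprojective over $\mathbb A^1$. The stable ones thus form a separated Deligne-Mumford stack with a quasiprojective coarse space. The map from $\cX$ to this stack only forgets level structures, so it is quasiprojective.
\end{proof}

The $\Gm$-fixed points of $\Fl$ are the elements of $\hW$. Those of $X$ therefore form the finite set
\[ \hW_d=\{w\in\hW : w^{-1}\alpha>0\text{ whenever }\hgt(\alpha)=d\}. \]
Put $x_w=w^{-1}\varrho$. If $w\in\hW_d$, then $\alpha_i(x_w)\ne0,-d$, and $ws_i\in\hW_d$ if and only if $\alpha_i(x_w)\ne d$. In that case we call $w$ and $ws_i$ {\em adjacent}. They are joined by the line $wP_i/I\subset X$. The set $\hW_d$ is closed under deleting the last letter of a reduced word, so it is connected by adjacency. In particular, $X$ is connected.

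Give $\fL_k$ the weight $-k$. The character of the tangent space at $w$ is the Euler characteristic
\[ T_w=\zeta^d(\fL_{\le0}+w\fL_{>0}-\fL)-(\mathfrak k+w\fL_{\ge0}-\fL). \]
Let $N_w(\zeta)$ be the sum of $\zeta^{\hgt(\alpha)}$ over the roots $\alpha>0$ with $w^{-1}\alpha<0$. Then
\begin{equation}\label{tangent}
T_w=r(\zeta+\dots+\zeta^{d-1})+(\zeta^d-1)\big(N_w(\zeta)-N_w(\zeta^{-1})\big).
\end{equation}
In particular, the $2n$ weights at any fixed point have sum $nd$.

\subsection{Reflections}\label{refl}
Let $u$ be the equivariant parameter. Everything below is homogeneous, so we may set $u=1$. By localization, $H=H^*_{\Gm}(X,\CC)/(u-1)$ is the algebra of functions on $\hW_d$. Denote its unit by $\one$, its primitive idempotents by $1_w$, and its Poincar\'e pairing by $\eta$. The line joining $w$ to $ws_i$ has tangent weight $\alpha_i(x_w)$ at $w$. So $c_1(\cL_\lambda)$ has an equivariant lift equal to the function $w\mapsto\lambda(x_w)$. We denote this function by $\lambda$, for any $\lambda\in\hat\ft^*$.

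The map $\cX\to\cX_{P_i}$ is the pull-back of the Grothendieck-Springer resolution of $\mathfrak l_{P_i}$, a reductive algebra of semisimple rank one. By Lemma~\ref{smooth} this is a smooth base change. The following facts thus reduce to $\mathfrak{sl}_2$.
\begin{itemize}
\item The fibers of positive dimension form a $\PP^1$-bundle $\mathcal B_i$ of codimension $2$ in $\cX$, lying over the hyperplane $\alpha_i=0$. Its normal bundle is $\mathcal O(-1)^{\oplus2}$ on each fiber.
\item Over $\alpha_i\ne0$ there is an involution of $\cX$ covering the reflection $s_i$ of $\fb$. It inverts $\cL_{\alpha_i}$ and fixes the line bundles coming from $\cX_{P_i}$, so it acts on curve classes by $s_i$.
\item Over a line $\CC\mu$ with $\alpha_i(\mu)\ne0$, the closure $\Gamma_i$ of the graph of this involution has central fiber $\Delta_X+Y_i$. Here $Y_i\subset X\times X$ consists of the pairs lying on a common fiber of $\mathcal B_i$.
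\end{itemize}
Let $s_i\in\End(H)$ be the self-adjoint operator defined by $\Delta_X+Y_i$. The divisor $\mathcal B_i\cap X$ contains $w$ exactly when $ws_i\in\hW_d$, and its normal weight there is $d-\alpha_i(x_w)$. By localization,
\begin{equation}\label{si}
(s_i\phi)(w)=\phi(w)+\frac{d-\alpha_i(x_w)}{\alpha_i(x_w)}\big(\phi(w)-\phi(ws_i)\big).
\end{equation}

The same formula defines operators on the polynomial functions on the affine space $\{\delta=h\}\subset\fb$. These give the polynomial representation of the trigonometric Cherednik algebra \cite{Ch2}. That is, they satisfy the relations of $\hW$ and
\begin{equation}\label{cross}
s_i\circ\lambda=(s_i\lambda)\circ s_i+d\langle\lambda,\alpha_i^\vee\rangle,\qquad\lambda\in\ft\oplus\CC\delta .
\end{equation}
On leading terms of polynomials, $\hW$ acts through $W$. The points $x_w$ are distinct in $\fb$, so $H$ is a quotient of this representation. In particular, $\ft$ generates the ring $H$, and $\hW$ acts on $H$ by isometries fixing $\one$. The off-diagonal coefficient in \eqref{si} is nonzero for adjacent points, so $H$ is irreducible under $\ft$ and $\hW$.

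\subsection{Rational curves}

\begin{Lemma}\label{curves}
Consider a map from $\Sigma=\PP^1$ to $\cX_\mu$.
\begin{enumerate}
\item If $\delta(\mu)\ne0$, it is a family of modifications at $0$ of a single object. The resulting map $\Sigma\to\Fl$ lands in the flag variety of a reductive group with roots $\{\alpha\in\hP : \alpha(\mu)=0\}$. Its class is a sum of the corresponding coroots.
\item If $\mu$ is a regular element of $\ft$, its class lies in $\ZZ K$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $\mathcal E$ be the bundle on $\Sigma\times\PP^1$. On $\Sigma\times\infty$ it has a unipotent reduction, so it is trivial there. The points $t$ for which $\mathcal E|_{\Sigma\times t}$ is nontrivial form the support of $R^1\mathrm{pr}_{2*}(\mathrm{ad}\,\mathcal E\otimes\mathcal O_\Sigma(-1))$, which is therefore finite. If $\delta(\mu)\ne0$, this torsion sheaf carries a connection away from $0$ and $\infty$, so it is supported at $0$.

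Away from this finite set, $\mathcal E$ and $\nabla$ are constant along $\Sigma$. So is the level structure at $\infty$, since $G[[t^{-1}]]/K_\infty$ is quasiaffine. Fix a point of $\Sigma$, and let $\vartheta\in\mu+\fL_{>0}$ be its operator $\nabla_\dd$ at $0$. Comparing the bundles near $0$ gives a map $\Sigma\to\Fl$ through the base point. It lands in the zero set of the vector field $\vartheta$.

After conjugation by $I^+$, the semisimple part of $\vartheta$ is $\mu$. So $\Sigma$ lands in the component of the zero set of $\mu$ through the base point. In case (1), this component is the flag variety of the centralizer of $\mu$. In case (2) it is a point. Then $\cL_\lambda$ has degree zero for all weights $\lambda\in\ft$, because it depends only on the flag at $0$.
\end{proof}

Define $Z_\beta\in\End(H)$ by the two-point genus zero invariants: $\eta(Z_\beta\phi,\phi')=\langle\phi,\phi'\rangle_{0,2,\beta}$.

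\begin{Prop}\label{twopoint}
Let $\beta\in\hQ_+\setminus\ZZ K$. If $\beta=k\alpha^\vee$ with $\alpha\in\hP_+$, then $Z_\beta=\frac dk(s_\alpha-1)$. Otherwise $Z_\beta=0$.
\end{Prop}

\begin{proof}
Choose $\mu\in\fb$ with $(\beta,\mu)=0$ and $\delta(\mu)\ne0$. Take it so general that a real root vanishes on $\mu$ only if its coroot is proportional to $\beta$. Choose a regular $\mu'\in\ft$ with $(\beta,\mu')\ne0$. Put $L=\CC\mu$ and $\Pi=L\oplus\CC\mu'$.

Let $\mathcal M$ be the stack of two-pointed genus zero stable maps of class $\beta$ to the smooth variety $\cX_\Pi$. By Lemma~\ref{curves}, all these maps lie over $L$. The evaluation maps are proper, because $\mathcal M$ is covered by the images of two stacks proper over $\cX_L$. One consists of the stable maps to $X$. The other consists of the stable maps, through the base point, to the fibers of the ind-projective family of modifications at $0$.

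Call two points {\em linked} if they are equal or joined by a chain of rational curves. We claim that in each fiber over $L$ the linked pairs have dimension at most $2n$. In $X\times X$ they are isotropic for the difference of the symplectic forms, since a two-form on a $\PP^1$-bundle comes from the base. For $\cX_\mu$ there are three cases.

a) $\beta$ is not a multiple of a real coroot. Then $\cX_\mu$ has no rational curves.

b) $\beta=k\alpha_i^\vee$. Then its rational curves are the fibers of $\mathcal B_i$.

c) $\beta=k\alpha^\vee$ with $\alpha$ not simple. Choose $i$ with $0<\hgt(s_i\alpha)<\hgt(\alpha)$. Then $\alpha_i(\mu)\ne0$, so $\cX_\mu\cong\cX_{s_i\mu}$, and we use induction on the height.

This proves the claim. The equivariant class $\cZ_\beta=\mathrm{ev}_*[\mathcal M]^{vir}$ has dimension $2n+1$ and is supported on linked pairs over $L$. So it is a cycle, and it is determined by its restriction over $L\setminus0$. The two-point class of $X$ is its Gysin restriction to $0\in\Pi$. As $\Pi/L$ has weight $d$, the excess intersection formula shows that $Z_\beta$ is $d$ times the specialization of $\cZ_\beta$ along $L$.

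In case a) we get $Z_\beta=0$. In case b), the multiple cover formula for a curve with normal bundle $\mathcal O(-1)^{\oplus2}$ gives the multiplicity $k^2/k^3$. So $\cZ_\beta$ specializes to $Y_i/k$, as required.

In case c), define $\cZ_{s_i\beta}$ using $s_i\mu$ and $s_i\mu'$. It agrees with the convolution $\Gamma_i\circ\cZ_\beta\circ\Gamma_i^t$ away from the central fiber. Both classes are supported on linked pairs, so they are equal. Specialization commutes with convolution \cite[Section 2.7]{CG}. Hence $Z_{s_i\beta}=s_iZ_\beta s_i$, and we conclude by induction.
\end{proof}

\subsection{Quantum multiplication}
Let $*$ be the quantum product on $H[[q]]$, where $q=(q_0,\dots,q_r)$ and $q_i=q^{\alpha_i^\vee}$. For $v\in\ft\oplus\CC\delta$ put
\begin{equation}\label{Dv}
D_v=v+d\sum_{\alpha\in\hP_+}\langle v,\alpha^\vee\rangle\frac{q^{\alpha^\vee}}{1-q^{\alpha^\vee}}\,s_\alpha,
\qquad \Theta=\prod_{\alpha\in\hP_+}(1-q^{\alpha^\vee}).
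\end{equation}
Let $\partial_\lambda$ be the derivation with $\partial_\lambda q^\beta=\langle\lambda,\beta\rangle q^\beta$. We can now state the first main result.

\begin{Thm}\label{QH}
The quantum cohomology ring of $X$ is semisimple and is generated by $\ft$. For $v\in\ft$ we have
\[ v*{}=D_v+d\,\partial_v\log\Theta,\qquad \Lambda*{}=-\frac1{2h}\sum_{p=1}^rD_{v_p}^2+C(q), \]
where $C(q)$ is the scalar determined by $\Lambda*\one=\Lambda$.
\end{Thm}

\begin{proof}
The first sentence holds at $q=0$, hence over $\CC[[q]]$. By the divisor equation, $\lambda*{}=\lambda+\sum_\beta\langle\lambda,\beta\rangle q^\beta Z_\beta$. Since $\langle v,K\rangle=0$, the formula for $v*{}$ follows from Proposition~\ref{twopoint}.

Consequently $\sum D_{v_p}^2$ is an operator of quantum multiplication, so it is determined by its value on $\one$. Let $\bar\alpha^\vee\in\ft\subset H$ be the finite part of $\alpha^\vee$. Modulo multiples of $\one$,
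\[ \sum_pD_{v_p}^2\one\equiv\sum_pv_p^2+d\sum_{\alpha\in\hP_+}\frac{q^{\alpha^\vee}}{1-q^{\alpha^\vee}}\big(\bar\alpha^\vee+s_\alpha(\bar\alpha^\vee)\big)\equiv\sum_pv_p^2 , \]
because $\hW$ acts on leading terms through $W$. Finally, $\sum v_p^2+2h\Lambda$ is the constant function $w\mapsto(x_w,x_w)=(\varrho,\varrho)$.
\end{proof}

\section{Wall-crossings and S-duality}

For $2g-2+l>0$, let
\[ \Omega_{g,l}:H^{\otimes l}\longrightarrow H^*(\overline M_{g,l})[[q]] \]
be the Gromov-Witten classes of $X$, defined by virtual localization. They form a cohomological field theory with unit. We introduce coordinates by
\[ q^\beta=\exp\langle a+2\pi\ii\tau\Lambda,\beta\rangle,\qquad (a,\tau)\in\cD=\ft\times\{\mathrm{Im}\,\tau>0\}. \]
The group $\hW$ acts on $\cD\subset\hat\ft^*/\CC\delta$. The {\em walls} are the hyperplanes on which $q^{\alpha^\vee}=1$ for some $\alpha\in\hP$. Let $\cK$ be the field of meromorphic functions on $\cD$. We will continue $\Omega$ to $\cD$ and find its symmetries there.

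\subsection{Elliptic Dunkl operators}\label{dunkl}
The translations in $\hW$ act unipotently on $H$. Their logarithms give commuting nilpotent operators $y_v$, linear in $v\in\ft$, with
\[ s_{\alpha+k\delta}=\exp(ky_{\alpha^\vee})\,s_\alpha,\qquad\alpha\in\Phi. \]
So $H$ is a module over the completion of the trigonometric Cherednik algebra in which power series in $y$ are allowed. We compute in this completion through its Dunkl embedding \cite{Ch2}
\[ v\longmapsto-h\,\partial^y_v+d\sum_{\alpha\in\Phi_+}\frac{(v,\alpha^\vee)}{1-\exp(y_{\alpha^\vee})}\,s_\alpha,\qquad \partial^y_v(y_{v'})=(v,v'). \]

With $p=e^{2\pi\ii\sigma}$, the Kronecker function is
\[ F_\sigma(x,Y)=\frac1{e^Y-1}-\sum_{k\ge0}\frac{e^xp^k}{1-e^xp^k}e^{kY}+\sum_{k\ge1}\frac{e^{-x}p^k}{1-e^{-x}p^k}e^{-kY}. \]
We regard it as a Laurent series in $Y$. By \cite[Section 3]{Za},
\begin{equation}\label{kron}
F_{-1/\sigma}(x/\sigma,Y/\sigma)=\sigma\exp\Big(\frac{xY}{2\pi\ii\sigma}\Big)F_\sigma(x,Y).
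\end{equation}
Collecting the roots $\pm\alpha+k\delta$ in \eqref{Dv}, we find
\begin{equation}\label{ell}
D_v=-h\,\partial^y_v-d\sum_{\alpha\in\Phi_+}(v,\alpha^\vee)\,F_{\ell_\alpha\tau}\big((a,\alpha^\vee),y_{\alpha^\vee}\big)\,s_\alpha .
\end{equation}
On $H$, the operator $s_{\alpha+k\delta}$ is polynomial in $k$. So $D_v$ converges near $q=0$ and is holomorphic on $\cD$ except for simple poles on the walls. By Theorem~\ref{QH}, every $\lambda*{}$ is holomorphic near $q=0$ and off the walls.

The elements
\begin{align*}
\xi_v&=v+d\sum_{\alpha\in\Phi_+}(v,\alpha^\vee)\Big(\frac1{\exp(y_{\alpha^\vee})-1}-\frac1{y_{\alpha^\vee}}\Big)s_\alpha\\
&=-h\,\partial^y_v-d\sum_{\alpha\in\Phi_+}\frac{(v,\alpha^\vee)}{y_{\alpha^\vee}}s_\alpha
\end{align*}
act on $H$. Together with $y$ and $W$ they generate the rational Cherednik algebra with parameter $d/h$. By section~\ref{refl}, $H$ is its unique simple module containing a $W$-invariant vector $\one$ killed by $y$. The operators $\xi_v$ are self-adjoint and the $y_v$ are skew-adjoint. Put
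\[ f=\frac1{2h}\sum_py_{v_p}^2,\qquad E=n+\frac1{2h}\sum_p(\xi_{v_p}y_{v_p}+y_{v_p}\xi_{v_p}). \]
Then $f$ is self-adjoint, $f\one=0$, and $[f,D_v]=y_v$. The operator $E$ is the usual grading element: it commutes with $W$, and $[E,\xi_v]=\xi_v$, $[E,y_v]=-y_v$. Its adjoint is $2n-E$. Since $y_v\xi_{v'}\one=h(1-d)(v,v')\one$, we have $E\one=0$, so the eigenvalues of $E$ are integers.

Let $G'$ be the simply connected group with the Langlands dual root system. We realize this system in the same space $\ft$ by $\alpha'=\alpha^\vee/\sqrt m$, so that
\[ \ell_{\alpha'}=m/\ell_\alpha,\qquad \alpha'^\vee=\sqrt m\,\alpha^\vee/\ell_\alpha . \]
A prime will denote the objects attached to $G'$ and the same $d$. The rational Cherednik algebra and its Dunkl embedding do not depend on the lengths of the roots. Hence there is a unique isomorphism of modules $H\cong H'$ preserving $\one$, and we identify the two spaces by it. By Schur's lemma,
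\[ \eta'=\gamma\,\eta\quad\text{for a constant }\gamma\ne0. \]
If $m=1$, then $G'=G$ and $\gamma=1$. Put
\begin{equation}\label{Sdata}
j=\sqrt m\,\tau,\quad \epsilon=\frac1{2\pi\ii\tau},\quad (a',\tau')=\Big(\frac aj,-\frac1{m\tau}\Big),\quad U=j^{-E}\exp(\epsilon y_a).
\end{equation}
Note that $U\one=\one$ and $U^*\eta'=\gamma j^{-2n}\eta$.

\begin{Lemma}\label{transform}
For $v\in\ft$ and $w\in\hW$,
\begin{align*}
w^{-1}D_{wv}\big(w(a,\tau)\big)\,w&=D_v(a,\tau),\\
U^{-1}D'_v(a',\tau')\,U&=j\big(D_v(a,\tau)-h\epsilon\,(a,v)\big).
\end{align*}
\end{Lemma}

\begin{proof}
It suffices to prove the first formula for $w=s_i$, which permutes $\hP_+\setminus\{\alpha_i\}$. It then follows from \eqref{cross} and $1+\frac{q_i}{1-q_i}=-\frac{q_i^{-1}}{1-q_i^{-1}}$.

For the second, note that conjugation by $j^E$ sends $y$ to $y/j$ and $\partial^y$ to $j\partial^y$. Fix $\alpha\in\Phi_+$ and put $\sigma=\ell_\alpha\tau$. Then $\ell_{\alpha'}\tau'=-1/\sigma$ and $\alpha'^\vee/j=\alpha^\vee/\sigma$. By \eqref{kron} and \eqref{ell}, the operator $j^{-1}j^ED'_v(a',\tau')j^{-E}$ equals
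\[ -h\,\partial_v^y-d\sum_{\alpha\in\Phi_+}(v,\alpha^\vee)\,F_{\ell_\alpha\tau}\big((a,\alpha^\vee),y_{\alpha^\vee}\big)\exp\big(\epsilon(a,\alpha)y_{\alpha^\vee}\big)s_\alpha . \]
Conjugation by $\exp(-\epsilon y_a)$ removes the exponential factors and adds $\epsilon(a,v)$ to $\partial^y_v$.
\end{proof}

We remark that the modularity of elliptic connections with values in Cherednik algebras is known from \cite{CEE, TY}. The Langlands duality of the corresponding Calogero-Moser potentials appears in \cite{BT}.

Let $\kappa$ be a formal variable. It will be the inverse of the loop parameter $z$.

\begin{Lemma}\label{rigid}
Suppose that $T\in\End(H)\otimes\cK((\kappa^{-1}))$ satisfies $\partial_vT=\kappa[D_v,T]$ for all $v\in\ft$. Then $T$ is a scalar.
\end{Lemma}

\begin{proof}
Near $q=0$, the joint eigenlines of the $D_v$ are labeled by $\hW_d$. We first show that, for fixed $\tau$ with $\mathrm{Im}\,\tau\gg0$, continuation in $a$ permutes them transitively.

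Let $w$ and $ws_i$ be adjacent and put $b=\alpha_i(x_w)$, so that $b\ne0,\pm d$. On the $q_i$-axis, all $D_v$ preserve the span of $1_w$ and $1_{ws_i}$. On this plane, \eqref{cross} gives
\[ D_{\alpha_i}^2=b^2+\frac{4d^2q_i}{(1-q_i)^2}, \]
and the eigenvalues of $D_{\alpha_i}$ are the two square roots. The right side has two simple zeros. Take a general loop in the axis which starts near $0$, runs around one of these zeros, and has winding number zero about $0$. It exchanges the two eigenlines. Now take all $\log q_k$ with $k\ne i$ equal, and determine them by $\log q^K=2\pi\ii\tau$. For $\mathrm{Im}\,\tau\gg0$ this gives a nearby loop in $\ft\times\{\tau\}$, which has the same effect. Transitivity follows, since $\hW_d$ is connected.

Let $T_0,T_1$ be the first two coefficients of $T$. Then $[D_v,T_0]=0$ and $\partial_vT_0=[D_v,T_1]$. So $T_0$ preserves the eigenlines, and its eigenvalues are locally constant in $a$. By transitivity they coincide for general $\tau$ with $\mathrm{Im}\,\tau\gg0$. Hence $T_0$ is a scalar independent of $a$. We subtract the leading term and repeat.
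\end{proof}

\subsection{Shift operators}
Let $M(\kappa)\in\End(H)(\kappa)[[q]]$ be the fundamental solution of the quantum connection, normalized by
\begin{equation}\label{M}
M\circ(\partial_\lambda-\kappa\,\lambda*{})=(\partial_\lambda-\kappa\lambda)\circ M,\qquad M|_{q=0}=1.
\end{equation}
Letting $\chi$ run over the weights of $T_w$, define
\begin{gather*}
\Delta_w(\kappa)=\prod_\chi\frac{\Gamma(\chi\kappa+\chi)}{\Gamma(\chi\kappa)}\in\CC(\kappa),\\
S(\kappa)=M(\kappa)^{-1}\,\mathrm{diag}\big(q^{\varrho-x_w}\Delta_w(\kappa)\big)\,M(\kappa+1).
\end{gather*}
Here $\varrho-x_w\in\hQ_+$, and it is zero only for $w=\id$. By \eqref{M},
\begin{equation}\label{Seq}
\partial_\lambda S=\kappa\,(\lambda*{})\,S-(\kappa+1)\,S\,(\lambda*{})+\lambda(\varrho)\,S .
\end{equation}
Also, $\log\det M$ is linear in $\kappa$ by \eqref{M}. Hence
\begin{equation}\label{det}
\det S(\kappa)\Big/\prod_{w\in\hW_d}\Delta_w(\kappa)\quad\text{is independent of }\kappa .
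\end{equation}

We need one geometric fact about $S$. The variety $X$ is projective over an affine space with a contracting action. So it has a shift operator $\mathbb S$, which acts on $H^*_{\Gm}(X)[z][[q]]$ without localization \cite[Section 3.3]{Ir}. We reverse the sign of $z$ in that reference. Then \cite[Theorem 3.14]{Ir} states that, on restrictions to fixed points,
\[ (\mathbb S\phi)(u,z)=z^{nd}\,S(u/z)\,\phi(u+z,z). \]
Apply this to the class of the point $w$, which is a nonzero multiple of $u^{2n}1_w$. We find that
\begin{equation}\label{poly}
(\kappa+1)^{2n}S(\kappa)\ \text{ is a polynomial in $\kappa$ of degree at most }n(d+2).
\end{equation}

\begin{Prop}\label{Smero}
The coefficients of the polynomial \eqref{poly} converge near $q=0$ and extend to meromorphic functions on $\cD$.
\end{Prop}

\begin{proof}
For each $\kappa\in\CC$, the value of the polynomial is a formal solution of \eqref{Seq}. This system has a simple pole in the direction $\sum q_i\,\partial/\partial q_i$, so the solution converges. It then continues along every path in $\cD$ which avoids the walls. By interpolation in $\kappa$, the same is true for the coefficients.

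Let $\mathcal V$ be the space of germs, at a base point, of solutions of \eqref{Seq} which are polynomials in $\kappa$ of degree at most $n(d+2)$. By interpolation again, $\mathcal V$ is finite dimensional and carries a monodromy action. Let $\mathsf m$ be a meridian of a wall $q^{\alpha^\vee}=1$. Along a transversal line in the $a$-direction, quantum multiplication has residue $d(1-s_\alpha)$. This is semisimple with eigenvalues among $0$ and $2d$. So for fixed general $\kappa$, the loop $\mathsf m$ acts semisimply on the solutions of \eqref{Seq}, with eigenvalues among $1$ and $e^{\pm4\pi\ii d\kappa}$.

For general $\kappa$, the last two numbers are not among the finitely many eigenvalues of $\mathsf m$ on $\mathcal V$. Hence $\mathsf m$ fixes the value at $\kappa$ of every element of $\mathcal V$. Thus it acts trivially on $\mathcal V$. As $\cD$ is simply connected, the meridians generate the fundamental group of the complement of the walls. So the coefficients are single valued. They are meromorphic along the walls because the singularities are regular.
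\end{proof}

We remark that the relation between shift operators and periodic monodromy is studied in general by Etingof and Varchenko \cite{EV}.

By Theorem~\ref{QH} and \eqref{Seq}, the scalar multiple $\widetilde S=\Theta^de^{-\langle a,\varrho\rangle}S$ has entries in $\cK(\kappa)$ and satisfies
\begin{equation}\label{Stilde}
\partial_v\widetilde S=\kappa D_v\widetilde S-(\kappa+1)\widetilde SD_v,\qquad v\in\ft .
\end{equation}

\subsection{$R$-matrices}
Put $z=1/\kappa$. The group of series $R=1+O(z)$ with $R(z)R^*(-z)=1$ acts on cohomological field theories with unit. We use the convention of \cite[Section 2]{PPZ} and write $R.\Omega$ for the action.

Let $e_w\in H[[q]]$ be the quantum idempotent with constant term $1_w$. Write the eigenvalue of $\lambda*{}$ on it as $\lambda(x_w)+\partial_\lambda\theta_w$, where $\theta_w\in\CC[[q]]$ has no constant term. By the Givental-Teleman classification \cite{Gi, Te}, we have $\Omega=R.\omega$ for a unique $R$, where $\omega$ is the degree zero part of $\Omega$. As in \cite{PT}, the divisor equation and Mumford's formula for the Hodge bundle give the following two properties.
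\begin{itemize}
\item The series $\Psi_w=\eta(e_w,e_w)^{-1/2}e^{\kappa\theta_w}Re_w\in H((z))[[q]]$ satisfies
\[ \partial_\lambda\Psi_w=\kappa\big(\lambda*\Psi_w-\lambda(x_w)\Psi_w\big). \]
\item At $q=0$ we have $R\,1_w=b_w1_w$, where
\[ b_w(\kappa)=\exp\Big(-\sum_\chi\sum_{k\ge1}\frac{B_{2k}}{2k(2k-1)}(\chi\kappa)^{1-2k}\Big). \]
\end{itemize}
From now on we write $R$ as a function of $\kappa$. Put
\[ c(\kappa)=\kappa^{nd}e^{-nd}(1+\kappa^{-1})^{nd(\kappa+1)-n}\in\CC((z)). \]
This series depends only on $n$ and $d$. Since the $2n$ weights of $T_w$ have sum $nd$, Stirling's formula gives
\begin{equation}\label{stirling}
\Delta_w(\kappa)\,\frac{b_w(\kappa+1)}{b_w(\kappa)}=c(\kappa)\prod_\chi\chi^\chi .
\end{equation}

Let $\cK_0$ be the differential field generated by the matrix entries of the $D_v$ and of the coefficients of \eqref{poly}. It is a subfield both of $\cK$ and of the fraction field of $\CC[[q]]$. The quantum product, and hence $\omega$, is defined over $\cK_0$.

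\begin{Prop}\label{Rchar}
The matrix $R$ has coefficients in $\cK_0$. Let $\mathcal F$ be a differential field extension of $\cK_0$ over which the quantum ring splits. Then $R$ is the only element of $1+z\End(H)\otimes\mathcal F[[z]]$ such that, for every primitive idempotent $e$:
\begin{enumerate}
\item the line spanned by $Re$ is invariant under $\partial_v-\kappa D_v$ for all $v\in\ft$;
\item $S(\kappa)R(\kappa+1)e\in\mathcal F^\times\cdot c(\kappa)R(\kappa)e$.
\end{enumerate}
\end{Prop}

\begin{proof}
We first check the conditions over the fraction field of $\CC[[q]]$. Condition (1) follows from the equation for $\Psi_w$. By \eqref{M}, the coefficient of $q^\beta1_{w'}$ in $M\Psi_w$ is killed by $\langle\lambda,\beta\rangle-\kappa\lambda(x_{w'}-x_w)$ for all $\lambda$. So $M\Psi_w$ is a constant multiple of $b_w(\kappa)1_w$. The definition of $S$ and \eqref{stirling} now give
\[ S(\kappa)R(\kappa+1)e_w=q^{\varrho-x_w}e^{-\theta_w}\Big(\prod_\chi\chi^\chi\Big)c(\kappa)R(\kappa)e_w , \]
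which is (2).

Now let $R$ be any solution over any $\mathcal F$. Choose $v$ such that $D_v$ has simple spectrum, and let $\cK_1\subset\mathcal F$ be the splitting field of its characteristic polynomial over $\cK_0$. Write $Re=\rho\,\phi$, where $\rho\in1+z\mathcal F[[z]]$, $\phi=e+\sum_{k\ge1}\phi_kz^k$, and $e*\phi_k=0$. Condition (1) determines the $\phi_k$ recursively, by differentiating and dividing by differences of eigenvalues of $D_v$. So they are defined over $\cK_1$.

Let $A\in\mathcal F^\times$ be the factor in (2). The $e$-component of (2) determines $A\rho(\kappa)/\rho(\kappa+1)$ as a series over $\cK_1$. Its constant term is $A$. Since $\kappa^{-k}-(\kappa+1)^{-k}=k\kappa^{-k-1}+\cdots$, its other terms determine $\log\rho$ recursively. Thus the solution is unique and is defined over $\cK_1$. The Galois group of $\cK_1/\cK_0$ commutes with the derivations and permutes the idempotents. By uniqueness, it fixes $R$.
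\end{proof}

\begin{Cor}\label{mero}
Every $\Omega_{g,l}$ converges near $q=0$ and extends to a meromorphic function on $\cD$.
\end{Cor}

\begin{proof}
Its coefficients are polynomials in those of $R$ and $\omega$, so they lie in $\cK_0$. A formal power series which is a quotient of convergent ones is convergent.
\end{proof}

\subsection{Transformation laws}
We write $\Omega(a,\tau)$ for the continued theory. Recall from section~\ref{dunkl} the operator $f$, the constant $\gamma$, and the notation \eqref{Sdata}. The following is the second main result.

\begin{Thm}\label{main}
Let $G$ be any simple, simply connected group and let $d>1$ be prime to $h$. The following identities hold on $\cD$ for all $g,l$ with $2g-2+l>0$.
\begin{enumerate}
\item {\em (Wall-crossing)} For every $w\in\hW$,
\[ \Omega_{g,l}\big(w(a,\tau)\big)\circ w^{\otimes l}=\Omega_{g,l}(a,\tau). \]
\item {\em (S-duality)} The classes $\Omega'$ of the Langlands dual space $X'$ satisfy
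\begin{multline*}
\Omega'_{g,l}\Big(\frac a{\sqrt m\,\tau},-\frac1{m\tau}\Big)\circ U^{\otimes l}\\
=\gamma^{1-g}(\sqrt m\,\tau)^{n(2g-2)}\Big(\exp\Big(-\frac{zf}{2\pi\ii\tau}\Big).\,\Omega(a,\tau)\Big)_{g,l}.
\end{multline*}
\end{enumerate}
\end{Thm}

\begin{proof}
We prove (2) first. All primed objects are evaluated at $(a',\tau')$ and regarded as functions of $(a,\tau)$. Put $V(\kappa)=U\exp(-\epsilon f/\kappa)$ and $Q=h\epsilon(a,a)/2$. We have $V^{-1}\partial_vV=\epsilon y_v$ and $[f,D_v]=y_v$. So Lemma~\ref{transform} gives
\begin{equation}\label{gauge}
V^{-1}\circ(\partial_v-\kappa j^{-1}D'_v)\circ V=\partial_v-\kappa D_v+\kappa\,\partial_vQ .
\end{equation}
It follows that
\[ S^\dagger=e^{-Q}\,V(\kappa)^{-1}\,\widetilde S'(\kappa)\,V(\kappa+1) \]
satisfies \eqref{Stilde}. By Proposition~\ref{Smero}, we may apply Lemma~\ref{rigid} to $S^\dagger\widetilde S^{-1}$. Hence $S^\dagger=\sigma\widetilde S$ for some $\sigma\in\cK(\kappa)^\times$.

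We claim that $\sigma$ is independent of $\kappa$. Since $f$ is nilpotent, $\det V$ is independent of $\kappa$. So \eqref{det} gives
\begin{equation}\label{sigma}
\sigma^{\dim H}\in\cK^\times\cdot\prod_{w\in\hW'_d}\Delta'_w\Big/\prod_{w\in\hW_d}\Delta_w .
\end{equation}
By \eqref{tangent},
\[ \sum T'_w-\sum T_w=(\zeta^d-1)\big(N(\zeta)-N(\zeta^{-1})\big) \]
for some $N\in\zeta\ZZ[\zeta]$. It suffices to show that $N=0$.

Suppose that $N$ has degree $k\ge1$, and put $\kappa_0=-1/(d+k)$. The factor $\Gamma(\chi\kappa+\chi)/\Gamma(\chi\kappa)$ has a zero or a pole at $\kappa_0$ exactly when $d+k$ divides $\chi$. The weights in the difference above lie between $-k$ and $d+k$, and $d+k$ occurs. So by \eqref{sigma}, $\sigma$ has a zero or a pole at $\kappa_0$.

On the other hand, $S$ is regular at $\kappa_0$ by \eqref{poly}. At $q=0$, its diagonal entry at $\id$ is $\Delta_\id(\kappa_0)$. This is nonzero, because the weights of $T_\id$ lie between $1$ and $d-1$. The same holds for $S'$, and $V$ is invertible at $\kappa_0$ and $\kappa_0+1$. Thus $\widetilde S$ and $S^\dagger$ are both regular and nonzero at $\kappa_0$. This contradiction proves the claim.

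By Lemma~\ref{transform} and $U\one=\one$, the map $U$ is an isomorphism of quantum rings. So it matches their primitive idempotents. Consider $V^{-1}R'U=1+O(z)$ over the algebraic closure of $\cK$. It satisfies condition (1) of Proposition~\ref{Rchar} by \eqref{gauge}. It satisfies condition (2) by the claim, since $c(\kappa)$ is the same for $G$ and $G'$. Hence it equals $R$, that is,
\[ U^{-1}R'U=\exp(-\epsilon zf)\,R . \]
Finally, $U^*\eta'=\gamma j^{-2n}\eta$, so $U^*\omega'_{g,l}=(\gamma j^{-2n})^{1-g}\omega_{g,l}$. This rescaling commutes with the action of $R$-matrices, and (2) follows.

The proof of (1) is the same, with $G'$ replaced by $G$, the point $(a',\tau')$ by $w(a,\tau)$, and both $U$ and $V$ by $w$. The first formula of Lemma~\ref{transform} gives the analogue of \eqref{gauge}, with $Q$ linear in $a$. The claim about $\sigma$ is immediate from \eqref{sigma}, and $w$ is an isometry.
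\end{proof}

\subsection{The holomorphic anomaly}\label{anomaly}
The correction by $f$ in Theorem~\ref{main} disappears after a nonholomorphic completion. Put
\[ \nu=\frac1{4\pi\,\mathrm{Im}\,\tau},\qquad \widehat\Omega=\exp(\nu zf).\Omega . \]
Each $\widehat\Omega_{g,l}$ is a polynomial in $\nu$ with meromorphic coefficients and constant term $\Omega_{g,l}$. Let $\mathbf f\in H\otimes H$ correspond to $f$ under $\eta$. Let $\iota$ denote the gluing maps to $\overline M_{g,l}$, and let $\psi_1,\dots,\psi_l$ be the cotangent classes.

\begin{Cor}
We have
\[ \widehat\Omega'_{g,l}(a',\tau')\circ U^{\otimes l}=\gamma^{1-g}j^{n(2g-2)}\,\widehat\Omega_{g,l}(a,\tau). \]
Moreover, for $\phi=(\phi_1,\dots,\phi_l)\in H^l$,
\begin{align*}
\frac{\partial}{\partial\nu}\widehat\Omega_{g,l}(\phi)={}&\frac12\,\iota_*\widehat\Omega_{g-1,l+2}(\phi,\mathbf f)-\sum_{k=1}^l\psi_k\,\widehat\Omega_{g,l}(\phi_1,\dots,f\phi_k,\dots,\phi_l)\\
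&+\frac12\sum\iota_*\big(\widehat\Omega_{g_1,|J|+1}\otimes\widehat\Omega_{g_2,l-|J|+1}\big)(\phi_J,\mathbf f,\phi_{J^c}),
\end{align*}
where the last sum runs over the stable splittings $g=g_1+g_2$, $J\subset\{1,\dots,l\}$.
\end{Cor}

\begin{proof}
The first formula follows from Theorem~\ref{main} (2), because $U^{-1}fU=j^{-2}f$ and $\nu(\tau')=j^2(\nu(\tau)+\epsilon)$. The second is the infinitesimal action of $zf$. There is no translation term, since $f\one=0$.
\end{proof}

Suppose that $G$ is simply laced and $E\phi_k=m_k\phi_k$. Then the classes $\Omega_{g,l}(\phi)$ transform as the components of a meromorphic vector-valued quasi-Jacobi form for $SL_2(\ZZ)$, with weights $n(2g-2)+\sum m_k$. The anomaly equation has the shape proved for elliptic curves in \cite{OP1}, and proposed by Oberdieck for Hilbert schemes of K3 surfaces \cite{Ob1} and for families of abelian varieties \cite{Ob2}.

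\end{document}
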